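\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}
\newcommand{\dd}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\vp}{\varphi}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Var}{\mathrm{Var}\,}

\begin{document}

\begin{center}
{\Large\bf An interacting continuum limit of\\[3mm]
hyperbolic sigma-models in two dimensions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small {\bf Abstract.}
The two-dimensional ${\rm SO}(1,N)$ sigma-model with the standard lattice
action is shown to be non-trivial in its invariant sector, for every
sufficiently large fixed $N$. As the bare coupling $1/\beta$ tends to infinity,
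a staggered invariant field becomes critical. Its subsequential continuum limits
exist in infinite volume and are translation invariant, reflection positive,
ergodic and non-Gaussian. The covariance is comparable to that of a massive free
field, whereas the generating functional grows like $\theta\ln\theta$ in the
source strength $\theta$, as it does for a $\cosh$ interaction.}

\section{Introduction}

In two dimensions the one-loop flow of a sigma-model with hyperbolic target
weakens the coupling at long distances, as in $\phi^4_4$ theory. This suggests
that all its continuum limits are free. Niedermaier and Seiler \cite{NS}
justified the $1/N$ expansion of the lattice model in finite volume, and asked
for a proof or disproof of this triviality in the ${\rm SO}(1,N)$ invariant
sector. The large $N$ computations of \cite{DNW} point towards triviality,
higher orders of perturbation theory have been read as evidence for a strong
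coupling fixed point \cite{FG}, and the review \cite{S} lists the question as
unsolved. For the compact ${\rm O}(3)$ model an interacting limit, reached as
$\beta\to\infty$, was recently announced \cite{OAI}.

We disprove triviality in two dimensions for all large $N$. The interacting
limit is reached as $\beta\to0$ at fixed $N$. In this regime the rescaled spins
$\sqrt\beta\,n_x$ approach the light cone. There the nearest neighbor action has
an additional symmetry: even spins can be multiplied by $e^{t}$ and odd spins by
$e^{-t}$. The corresponding soft mode is ${\rm SO}(1,N)$ invariant, and a small
$\beta>0$ gives it a $\cosh$ potential. We show that this interaction survives
the continuum limit. The precise result is Theorem 3.1.

The proof starts from the convexity of the action for the horospherical height.
It was discovered by Spencer and Zirnbauer \cite{SZ} and derived from the
matrix-tree theorem in \cite{NS}. The uniform convexity used in \cite{SZ} is
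proportional to $\beta$ and is lost in our limit. We replace it by a local bound
on the spanning tree term, which does not involve $\beta$. A multiscale argument
then controls the exponential of the soft mode. This step plays the role of
Kahane's theory of multiplicative chaos \cite{K}, which underlies recent work on
the sinh-Gordon model \cite{ABBD,BOW} but needs a Gaussian reference measure.
Non-Gaussianity is read off from the tails, as was done for $\Phi^4_3$ in
\cite{HS}.

\section{Invariant fields via horospherical coordinates}

Let $\Lambda=(\Z/L\Z)^2$ with $L\geq4$ even, $V=L^2$, and
$\eps_x=(-1)^{x_1+x_2}$. A site is called even or odd according to the sign of
$\eps_x$. The spins take values in
$\{n\in\R^{1,N}:n\cdot n=1,\ n^0>0\}$, with invariant measure $d\Omega$. As in
\cite{NS} one spin is frozen at $n^\uparrow=(1,0,\dots,0)$, and the model is the
probability measure
\begin{equation}
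\mu_L\;\propto\;
\exp\Big\{-\beta\sum_{\bra xy\ket}(n_x\cdot n_y-1)\Big\}\,
\delta(n_{x_0},n^\uparrow)\prod_x d\Omega(n_x)\,.
\end{equation}
The law of the invariants $n_x\cdot n_y$ does not depend on $x_0$
\cite[Section 2]{NS}, so it has all lattice symmetries. Our fields are built
from the local invariant
\begin{equation}
I_x=\sum_{y\sim x}\,\sum_{y'\sim x}n_y\cdot n_{y'}\,.
\end{equation}

Put $\alpha=(N-1)/2$. In the horospherical coordinates $u=\ln(n^0-n^1)$,
$\vec s=e^{-u}(n^2,\dots,n^N)$ one has
\begin{equation}\label{horo}
n_x\cdot n_y=\cosh(u_x-u_y)+\tfrac12e^{u_x+u_y}|\vec s_x-\vec s_y|^2,
\qquad d\Omega=e^{2\alpha u}\,du\,d\vec s\,.
\end{equation}
Define the convex function $H=\alpha\Phi+U$ by
\begin{equation}
\Phi(u)=\ln\sum_T\exp\sum_x\Big(\deg_T(x)-2+\frac2V\Big)u_x\,,\qquad
U(u)=\beta\sum_{\bra xy\ket}\cosh(u_x-u_y)\,,
\end{equation}
where $T$ runs over the spanning trees of $\Lambda$. It depends only on
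differences of the $u_x$. Let $\nu_L\propto e^{-H}du$ be the resulting
probability measure on $\{\sum_xu_x=0\}$, and write $\bra\ \ket$ and
$\mathrm{Var}$ for its mean and variance. It has all lattice symmetries.
Finally set
\begin{equation}\label{WBG}
W_x=\beta\sum_{y\sim x}e^{u_y-u_x},\qquad B_x=\beta\sqrt{I_x}\,,\qquad
\Gamma_x=\frac{B_x^2}{2W_x}\,.
\end{equation}

PROPOSITION 2.1. {\it (a) Under $\mu_L$ the differences of the $u_x$ have the
same law as under the probability measure proportional to
$e^{-2\alpha u_{x_0}}\nu_L$.

(b) Fix a parity. Under $\mu_L$, given all $B_x$ of that parity, the $\Gamma_x$
of that parity with $x\neq x_0$ are independent. Their laws are $\rho_{B_x}$,
where
\[
\rho_B(d\gamma)\propto\gamma^{\alpha-1}e^{-\gamma-B^2/4\gamma}\,d\gamma\,,
\qquad\gamma>0\,.
\]

(c) Let $O$ be a bounded Lipschitz function of finitely many differences
$u_x-u_y$, and let $\bar O$ be the average of its translates by even vectors.
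At fixed $\beta$ and $N$, $\mu_L(\bar O)-\bra O\ket\to0$ as $L\to\infty$.}

{\it Proof.} (a) By (\ref{horo}) the $\vec s$ integration gives
$(\det\widehat\Delta)^{-\alpha}$. Here $\widehat\Delta$ is the Laplacian with
conductances $\beta e^{u_x+u_y}$, with row and column $x_0$ deleted. By the
matrix-tree theorem $\det\widehat\Delta=\beta^{V-1}\sum_T\exp\sum_x\deg_T(x)u_x$.
The density on $\{u_{x_0}=0\}$ is therefore proportional to
$\exp(-H+2\alpha V^{-1}\sum_xu_x)$. Subtracting the spatial average from $u$
gives the claim.

(b) Condition on the spins of the other parity. The remaining spins are then
independent, with weights $\exp(-B_x\,n_x\cdot\hat m)$, where $\hat m$ is the
unit vector along $\sum_{y\sim x}n_y$. Its height $\hat u$ satisfies
$e^{\hat u}=I_x^{-1/2}\sum_{y\sim x}e^{u_y}$. Integrating out $\vec s_x$ leaves
the weight $\exp(\alpha u_x-B_x\cosh(u_x-\hat u))$. Now substitute
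$\Gamma_x=\frac12B_xe^{u_x-\hat u}$.

(c) The second derivative of $H$ in a direction $h$ is at least
$\beta\sum_{\bra xy\ket}(h_x-h_y)^2$. Hence
$\bra e^{F-\bra F\ket}\ket\leq e^{\kappa^2/2\beta}$ whenever $F$ is
$\kappa$-Lipschitz for the norm $(\sum(h_x-h_y)^2)^{1/2}$, see \cite{BoL}. One
can take $\kappa=O(\sqrt L)$ for $u_{x_0}$ and $\kappa=O(1/L)$ for $\bar O$.
Since $\bra e^{-2\alpha u_{x_0}}\ket\geq1$, the density in (a) has $L^2(\nu_L)$
norm $e^{O(L)}$. On the other hand $\nu_L(|\bar O-\bra O\ket|>\delta)$ is
exponentially small in $L^2$ for each $\delta>0$. The Cauchy--Schwarz inequality
finishes the proof. $\Box$

The term $\Phi$ is unchanged by the staggered shift $u_x\mapsto u_x+t\eps_x$.
The following variables isolate this mode. Label plaquettes by their lower left
corners. For a plaquette $p$ with even corners $x,x'$ and odd corners $y,y'$ put
\begin{align}
\vp_p&=\tfrac12(u_y+u_{y'}-u_x-u_{x'})\,,\qquad
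g_p=|u_x-u_{x'}|+|u_y-u_{y'}|\,,\nonumber\\
v_p^\pm&=\ln\beta\pm\vp_p+\ln\cosh\frac{u_x-u_{x'}}2+\ln\cosh\frac{u_y-u_{y'}}2\,.
\label{plaq}
\end{align}
The $v^\pm_p$ are convex in $u$. Orient each edge $e$ from even to odd, and let
$\eta_e$ be the increment of $u$ along it. Then
\begin{equation}\label{Uv}
e^{v_p^\pm}=\frac\beta4\sum_{e\subset p}e^{\pm\eta_e},\qquad
U=\sum_p\big(e^{v_p^+}+e^{v_p^-}\big)\,.
\end{equation}
Since $|\vp_p-\eta_e|\leq g_p/2$ for $e\subset p$, plaquettes sharing an edge
obey
\begin{equation}\label{adj}
|\vp_p-\vp_q|\leq\tfrac12(g_p+g_q)\,.
\end{equation}
A lattice symmetry that exchanges the parities reverses the sign of $\vp$ and
exchanges $v^+$ with $v^-$. In particular $\bra\vp_p\ket=0$.

Below, $C$ and $c$ denote positive absolute constants, while $K$ may depend on
$N$ and on its subscripts. None of them depends on $\beta$ or $L$. Write
$\psi(z)=\min(z^2,|z|)$, $\chi(z)=e^z-1-z$, $G_p=\sum_{|q-p|_\infty\leq1}g_q$, and
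\[
D(h|u)=H(u+h)-H(u)-\dd_hH(u)\geq0\,.
\]

LEMMA 2.2. {\it There is an absolute constant $c_0>0$ such that, with
$\om_p(u)=c_0\alpha e^{-4G_p(u)}$,
\begin{align}
D(h|u)&\geq\sum_p\om_p(u)\,\psi(g_p(h))
+\sum_{p,\pm}e^{v_p^\pm(u)}\chi\big(v_p^\pm(u+h)-v_p^\pm(u)\big)\,,
\label{Dlow}\\
D(h|u)&\leq\sum_{\bra xy\ket}\Big[\frac\alpha2(h_x+h_y)^2
+2\beta\cosh(u_x-u_y)\big(\cosh(h_x-h_y)-1\big)\Big]\,.
\label{Dup}
\end{align}
Moreover, if $N$ exceeds an absolute constant, then
\begin{equation}\label{mom}
\bra g_p\ket\leq C\alpha^{-1/2},\qquad
\bra\om_p^{-r}\ket\leq2(c_0\alpha)^{-r}\quad(0\leq r\leq8)\,.
\end{equation}}

{\it Proof.} By (\ref{Uv}) and the convexity of $v_p^\pm$, the contribution of
$U$ to $D$ is at least the second sum in (\ref{Dlow}).

Let ${\bf P}$ and ${\bf E}$ refer to the random spanning tree with edge weights
$e^{u_x+u_y}$, and let $X=\sum_{\bra xy\ket\in T}(h_x+h_y)$. The contribution of
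$\Phi$ to $D$ is $\alpha(\ln{\bf E}e^X-{\bf E}X)$. Call a plaquette full if three
of its edges belong to $T$. Fix one of the four classes of vertex-disjoint
plaquettes given by the cosets of $2\Z^2$. Condition on the set of full
plaquettes in this class and on the part of $T$ outside them.

Every choice of the missing edges of these full plaquettes gives a spanning
tree. So the missing edges are conditionally independent. Each is obtained by
choosing an even and an odd corner independently, with probabilities
proportional to $e^{-u}$. Each such choice is a Bernoulli variable whose
parameter $a$ obeys $a(1-a)\geq\frac14e^{-g_p(u)}$. Its centered cumulant
generating function has second derivative at least $a(1-a)e^{-|z|}$ at $z$, and
is therefore at least $a(1-a)\psi(z)/3$. Jensen's inequality for the average
over the conditioning gives
\[
\ln{\bf E}e^X-{\bf E}X\geq
c\sum_{p\ {\rm in\ the\ class}}{\bf P}(p\mbox{ is full})\,
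e^{-g_p(u)}\psi(g_p(h))\,.
\]
To bound the probability, run Wilson's algorithm \cite{W} rooted at a corner of
$p$, starting from the other three corners in cyclic order. If each walk steps
at once to the preceding corner, then $p$ is full. A step from a corner $x$ to a
given neighbor $y$ has probability
$e^{u_y}/\sum_{y'\sim x}e^{u_{y'}}\geq\frac14e^{-G_p}$. Thus
${\bf P}(p\mbox{ is full})\geq4^{-3}e^{-3G_p}$. Averaging over the four classes
proves (\ref{Dlow}).

Up to an affine function, $\Phi=\ln\det\widehat\Delta$. Hence
\[
\dd_h^2\Phi\leq{\rm Tr}\,\widehat\Delta^{-1}\dd_h^2\widehat\Delta
=\sum_{\bra xy\ket}(h_x+h_y)^2\,{\bf P}(\bra xy\ket\in T)\,.
\]
Together with
$\cosh(\eta+z)-\cosh\eta-z\sinh\eta\leq2\cosh\eta\,(\cosh z-1)$ this gives
(\ref{Dup}).

Translation invariance gives $\nabla H(0)=0$. By (\ref{Dlow}), convexity and an
integration by parts,
\[
c_0\alpha V\bra\psi(g_p)\ket\leq\bra H(u)-H(0)\ket
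\leq\bra u\cdot\nabla H\ket=V-1\,.
\]
This is the first bound in (\ref{mom}). Borell's lemma \cite{Bo} states that a
seminorm $G$ obeys $\|G\|_{L^r}\leq Cr\|G\|_{L^1}$, $r\geq1$, under any
log-concave probability measure. Hence $\bra e^{32G_p}\ket\leq2$ for large $N$.
$\Box$

From now on $N\geq N_0$, where $N_0$ is a sufficiently large absolute constant.
We use two general inequalities for the log-concave measure $\nu_L$. The first
is that of Brascamp and Lieb \cite{BL}: for locally Lipschitz $F\in L^2$,
\begin{equation}\label{BL}
\Var F\leq\Big\bra\sup_h\frac{(\dd_hF)^2}{\dd_h^2H}\Big\ket\,.
\end{equation}
The second is due to Bobkov and Ledoux \cite{BoL}; we use the form in
\cite[Proposition 1]{CE}. For a probability measure $\rho\ll\nu_L$, the infimum
of the mean of $D(u'-u|u)$ over couplings of $u\sim\nu_L$ and $u'\sim\rho$ is at
most the relative entropy of $\rho$ with respect to $\nu_L$. Take
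$\rho\propto e^F\nu_L$ with $F$ continuous and bounded above, or take
$\rho=\nu_L(\,\cdot\,|A)$ with $A$ closed. This gives
\begin{align}
\ln\bra e^F\ket&\leq\big\bra\sup_h\,[F(u+h)-D(h|u)]\big\ket\,,\label{TF}\\
\ln\nu_L(A)&\leq-\big\bra\inf_{h:\,u+h\in A}D(h|u)\big\ket\,.\label{TA}
\end{align}
The weights $\om_p$ in (\ref{Dlow}) are thereby evaluated only under $\nu_L$
itself, where (\ref{mom}) applies. We will combine these bounds with
\begin{equation}\label{young}
sz\leq\om\,\psi(z)+s^2/\om\qquad(z\geq0,\ 0\leq s\leq\om)\,.
\end{equation}
Say that $F$ has {\it profile} $\Theta=(\Theta_p)$, with deterministic
$\Theta_p\geq0$, if $|F(u+h)-F(u)|\leq\sum_p\Theta_pg_p(h)$ for all $u,h$.

LEMMA 2.3. {\it If $F$ has profile $\Theta$ and
$\|\Theta\|_{\ell^3}\leq c\sqrt\alpha$, then
\[
\big\bra e^{\sqrt\alpha\,|F-\bra F\ket|}\big\ket
\leq C\exp\big(C\|\Theta\|_{\ell^2}^2\big)\,.
\]}

{\it Proof.} Put $s_p=8\sqrt\alpha\,\Theta_p$ and let $m$ be a median of $F$. By
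(\ref{mom}) with $r=3$, the probability that $s_p>\om_p$ for some $p$ is at most
$1/8$. By (\ref{mom}) with $r=1$, the probability that
$\sum_ps_p^2/\om_p>C\|\Theta\|^2_{\ell^2}$ is at most $1/8$. So with probability
at least $1/4$ neither event occurs and $F(u)\leq m$. For such $u$ and
$F(u+h)\geq m+t$, (\ref{Dlow}) and (\ref{young}) give
$D(h|u)\geq8\sqrt\alpha\,t-C\|\Theta\|_{\ell^2}^2$. By (\ref{TA}),
\[
\nu_L(F\geq m+t)\leq\exp\big(-2\sqrt\alpha\,t+C\|\Theta\|_{\ell^2}^2\big)\,.
\]
The same holds for $-F$. Integration over $t$ proves the claim with $m$ in place
of $\bra F\ket$, and Jensen's inequality then bounds $|m-\bra F\ket|$. $\Box$

\section{Continuum limit at strong coupling}

A {\it state} at coupling $\beta$ is a weak limit point of the law of $(I_x)$
under $\mu_L$, as $L\to\infty$ through even integers. Given a length $\xi$ and
$f\in C_c^\infty(\R^2)$, define the invariant fields
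\begin{equation}\label{fields}
\sigma_\beta(f)=\frac1{\xi^2}\sum_xf(x/\xi)\,\eps_x\ln(\beta I_x)\,,\quad
\cV_\beta^\pm(f)=\frac{\beta^2}{2(N-3)}\sum_{\eps_x=\pm1}f(x/\xi)\,I_x\,.
\end{equation}
Write $\|f\|_{-1}^2=(f,(1-\Delta)^{-1}f)$, with $\Delta$ the Laplacian on $\R^2$.

THEOREM 3.1. {\it Fix $N\geq N_0$. States exist, and to every state at small
$\beta$ one can assign a length $\xi$ with
\begin{equation}\label{xi}
c\,\beta^{-1/2+C/\sqrt N}\leq\xi\leq3\beta^{-1/2}
\end{equation}
such that the following holds. Every sequence of states with $\beta\to0$ has a
subsequence along which the fields (\ref{fields}) converge jointly in law, and
all their mixed moments converge. The limit consists of a random tempered
distribution $\sigma$ and two random measures $\cV^\pm$ on $\R^2$. Every such
limit has the following properties.

(1) The joint law is invariant under translations, under the symmetries of the
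square, and under $(\sigma,\cV^\pm)\mapsto(-\sigma,\cV^\mp)$. It is reflection
positive with respect to both axes. The law of $\sigma$ is ergodic under the
translations along either axis.

(2) For all $f\in C_c^\infty(\R^2)$,
\[
K^{-1}\|f\|_{-1}^2\leq\E\,\sigma(f)^2\leq K\|f\|_{-1}^2\,.
\]

(3) For all $f\in C_c^\infty(\R^2)$,
\[
\|f\|_{L^1}\leq
\liminf_{\theta\to\infty}\frac{\ln\E e^{\theta\sigma(f)}}{\theta\ln\theta}\leq
\limsup_{\theta\to\infty}\frac{\ln\E e^{\theta\sigma(f)}}{\theta\ln\theta}\leq
\Big(1+\frac C{\sqrt N}\Big)\|f\|_{L^1}\,.
\]
In particular $\sigma(f)$ is not Gaussian for any $f\neq0$.

(4) With $q$ running over the squares of the grid $3^{-k}\Z^2$,
\[
\sigma(f)=\lim_{k\to\infty}\frac12\sum_q\Big(\int_qf\Big)
\ln\frac{\cV^+(q)}{\cV^-(q)}\qquad\mbox{in mean square.}
\]}

{\it Remarks.} (i) The moments of $\cV_\beta^\pm$ are smeared, multiplicatively
renormalized versions of the correlators of products
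$n_{x_1}\!\cdot n_{y_1}\cdots n_{x_r}\!\cdot n_{y_r}$ considered in \cite{NS}.
By (4), these polynomial invariants generate the interacting field $\sigma$.

(ii) The Legendre transform of the classical action
$\int(|\nabla w|^2+\cosh w)$, evaluated at $\theta f$, behaves like
$\|f\|_{L^1}\theta\ln\theta$. For a free field the growth would be quadratic.

(iii) The soft mode is visible in the large $N$ formulas of \cite{DNW}. By their
Eqs.~(4.7) and (4.9), the polarization function at momentum $(\pi,\pi)$ equals
$-1/(4\lambda)$, where $\lambda=(N+1)/\beta$. It vanishes as
$\lambda\to\infty$. Their discussion of the continuum limit of the two-point
function concerns momenta near zero.

Two lemmas about $\nu_L$ prepare the proof. A {\it square} $Q$ is a block of
$\ell\times\ell$ plaquettes in any position, where $\ell\leq L/2$ is a power of
$3$. Its subsquares of depth $k$ are the $9^k$ squares of side
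$3^{-k}\ell\geq1$ that tile it. Let $\vp_Q$ be the average of $\vp_p$ over $Q$,
and put
\[
\|h\|_Q=\frac1\ell\sum_{p\in Q}g_p(h)\,,\qquad
M^\pm(Q)=\sum_{p\in Q}e^{v_p^\pm},\qquad
\pi_Q^\pm(p)=\frac{e^{v_p^\pm}}{M^\pm(Q)}\,.
\]
By (\ref{adj}) and the $\ell^1$ Poincar\'e inequality on a square,
\begin{equation}\label{poin}
\ell^{-2}\sum_{p\in Q}|\vp_p(h)-\vp_Q(h)|\leq C\|h\|_Q\,.
\end{equation}
Call a probability measure $\pi$ on $Q$ {\it $A$-regular} if
$\pi(Q')\leq A\,3^{-3k/2}$ for every $k\geq0$ and every subsquare $Q'$ of depth
$k$. For such $\pi$,
\begin{equation}\label{reg}
\Big|\sum_p\pi(p)\big[v_p^\pm(u+h)-v_p^\pm(u)\big]\mp\vp_Q(h)\Big|
\leq CA\|h\|_Q\,.
\end{equation}
To see this, write $\vp_p-\vp_Q$ as a telescoping sum over the subsquares
containing $p$. By (\ref{poin}), depth $k$ contributes at most
$C\sum_{Q'}\pi(Q')\|h\|_{Q'}\leq CA3^{-k/2}\|h\|_Q$. The $\ln\cosh$ terms in
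(\ref{plaq}) contribute at most $\sum_p\pi(p)g_p(h)\leq A\|h\|_Q$.

The first lemma says that $M^\pm$ behaves like $e^{\pm\vp}$ on every scale.

LEMMA 3.2. {\it There are numbers $b_\ell$ with
\begin{equation}\label{bl}
0\leq b_1-\ln\beta\leq C\alpha^{-1/2},\qquad
0\leq b_{3\ell}-b_\ell-\ln9\leq C\alpha^{-1/2},
\end{equation}
and random variables $Z_Q\geq0$ with $\bra e^{\sqrt\alpha Z_Q}\ket\leq C$, such
that for each square $Q$ of side $\ell$
\begin{equation}\label{MZ}
|\ln M^\pm(Q)-b_\ell\mp\vp_Q|\leq Z_Q\,,\qquad
\pi_Q^\pm\mbox{ is $e^{2Z_Q}$-regular}\,.
\end{equation}
Moreover $\bra|\vp_{Q'}-\vp_Q|\ket\leq Ck\alpha^{-1/2}$ for every subsquare $Q'$
of depth $k$.}

{\it Proof.} We restrict the Gibbs variational principle to regular measures:
\[
Y^\pm(Q)=\max_{\pi\ 1\text{-regular}}\ \sum_{p\in Q}\pi(p)
\big[v_p^\pm-\ln\pi(p)\big]\,.
\]
Then $Y^\pm(Q)\leq\ln M^\pm(Q)$, with equality if $\pi_Q^\pm$ is $1$-regular.
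Since $\ell$ is odd, reflection in a center line of $Q$ exchanges the parities.
Together with translation invariance this shows that
$b_\ell:=\bra Y^\pm(Q)\ket$ depends neither on the sign nor on the position of
$Q$. The bounds on $b_1$ follow from (\ref{plaq}) and (\ref{mom}). The equal
mixture of $1$-regular measures on the nine subsquares of depth one is
$1$-regular. Hence $b_{3\ell}\geq b_\ell+\ln9$.

Let $Q=Q_0\supset\dots\supset Q_k=Q'$ be a chain of subsquares, with sides
$\ell_i=3^{-i}\ell$. By (\ref{poin}) and (\ref{reg}), the centered variables
\[
\vp_{Q'}-\vp_Q\qquad\mbox{and}\qquad
X^\pm_{Q'}:=Y^\pm(Q')-b_{\ell_k}\mp\vp_Q
\]
have profile $\Theta=C\sum_{i\leq k}\ell_i^{-1}1_{Q_i}$. On
$Q_i\setminus Q_{i+1}$ and on $Q_k$ this is at most $C/\ell_i$ and $C/\ell_k$
respectively. So $\|\Theta\|_{\ell^2}^2\leq C(k+1)$ and
$\|\Theta\|_{\ell^3}\leq C$. Lemma 2.3 gives
\begin{equation}\label{X}
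\big\bra e^{\sqrt\alpha|X^\pm_{Q'}|}\big\ket\leq Ce^{Ck}.
\end{equation}
It also gives the last assertion for $k=1$, and hence for all $k$.

Let $\cM^\pm$ be the maximum of $3^{3k/2}M^\pm(Q')$ over all subsquares $Q'$ of
all depths $k\geq0$. If $Q'$ attains this maximum, comparison with its own
subsquares shows that $\pi_{Q'}^\pm$ is $1$-regular. For this $Q'$ we therefore
have $\ln M^\pm(Q')=Y^\pm(Q')$. Using $b_{\ell_k}\leq b_\ell-k\ln9$ we get
\begin{equation}\label{chain}
X_Q^\pm\leq\ln M^\pm(Q)-b_\ell\mp\vp_Q\leq\ln\cM^\pm-b_\ell\mp\vp_Q
\leq\max_{k,Q'}\Big[X^\pm_{Q'}-\frac k2\ln3\Big].
\end{equation}
Define $Z_Q$ as the maximum, over both signs, of $-X_Q^\pm$ and of the right
hand side of (\ref{chain}). Then $\cM^\pm\leq e^{2Z_Q}M^\pm(Q)$, and (\ref{MZ})
follows. By (\ref{X}), for large $\alpha$,
\[
\bra e^{\sqrt\alpha Z_Q}\ket
\leq C\sum_{k\geq0}9^ke^{Ck}\,3^{-k\sqrt\alpha/2}\leq C\,.
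\]
Finally, let $Q$ have side $3\ell$ and let $Q'$ run over its subsquares of depth
one. By (\ref{MZ}),
\[
b_{3\ell}\leq\bra\ln M^+(Q)\ket
\leq\ln9+b_\ell+\sum_{Q'}\big\bra|\vp_{Q'}-\vp_Q|+Z_{Q'}\big\ket\,.
\]
The last sum is at most $C\alpha^{-1/2}$. $\Box$

For small $\beta$ and large $L$, {\it define $\xi$ as the smallest power of $3$
with $b_\xi\geq0$.} By (\ref{bl}) we have $0\leq b_\xi\leq C$, and (\ref{xi})
holds. For $f$ of compact support and $L$ large put
\[
\vp(f)=\xi^{-2}\sum_pf(p/\xi)\vp_p\,,\quad
M^\pm(f)=\sum_pf(p/\xi)e^{v^\pm_p},\quad
\|f\|_\xi^2=\xi^{-2}\sum_pf(p/\xi)^2.
\]

LEMMA 3.3. {\it Let $Q$ denote squares of side $\xi$.

(a) Suppose that
$|\dd_hF|\leq\sum_Qs_Q\big(|\vp_Q(h)|+\|h\|_Q\big)+\sum_p\Theta_pg_p(h)$, with
disjoint squares and deterministic coefficients. Then
$\Var F\leq K(\sum_Qs_Q^2+\sum_p\Theta_p^2)$.

(b) Both $\bra\vp(f)^2\ket$ and $\bra\vp(\nabla_jf)^2\ket$ are at most
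$K\|f\|_\xi^2$, where $\nabla_jf=\xi[f(\cdot+e_j/\xi)-f]$.

(c) The variable $U_Q=M^+(Q)+M^-(Q)$ satisfies $\bra U_Q^r\ket\leq K_r$ for all
$r\geq1$. In particular $\beta\bra\cosh\eta_e\ket\leq K\xi^{-2}$.}

{\it Proof.} For a square $Q$ of any side $\ell$ put
\[
\cH_Q(h)=\sum_{p\in Q}\Big[\om_pg_p(h)^2
+\sum_\pm e^{v_p^\pm}(\dd_hv_p^\pm)^2\Big],\quad
A_Q=e^{4Z_Q}\Big(1+\ell^{-2}\sum_{p\in Q}\om_p^{-1}\Big).
\]
Then $\bra A_Q\ket\leq K$. Letting $h\to0$ in (\ref{Dlow}) shows that $\dd_h^2H$
dominates both $\sum_p\om_pg_p(h)^2$ and $\sum_Q\cH_Q(h)$, for any disjoint
squares. By Cauchy--Schwarz,
\begin{equation}\label{CS}
e^{4Z_Q}\|h\|_Q^2\leq A_Q\cH_Q(h)\,.
\end{equation}

(a) Choose the sign with $\pm\vp_Q(u)\geq0$. Since $b_\xi\geq0$, (\ref{MZ})
gives $M^\pm(Q)\geq e^{-Z_Q}$. Thus
$(\sum_p\pi_Q^\pm(p)\dd_hv^\pm_p)^2\leq e^{Z_Q}\cH_Q(h)$. By (\ref{reg}) and
(\ref{CS}) it follows that $\vp_Q(h)^2+\|h\|_Q^2\leq CA_Q\cH_Q(h)$. Hence
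\[
(\dd_hF)^2\leq C\Big(\sum_Qs_Q^2A_Q+\sum_p\Theta_p^2/\om_p\Big)\,\dd_h^2H\,,
\]
and (\ref{BL}) applies.

(b) Tile the support by squares of side $\xi$, and on each subtract the average
$\bar f_Q$ from $f(\cdot/\xi)$. The averages give $s_Q=|\bar f_Q|$. The Neumann
Laplacian on $Q$ has a gap of order $\xi^{-2}$. So the remainder of $\vp(f)$ can
be written as a sum $\sum\vartheta_{pp'}(\vp_p-\vp_{p'})$ over adjacent
plaquettes, with $\sum\vartheta_{pp'}^2\leq C\|f\|_\xi^2$. Summation by parts
gives $\vp(\nabla_jf)$ the same form. Now use (\ref{adj}) and (a).

(c) By (a) we have $\bra\vp_Q^2\ket\leq K$, so (\ref{MZ}) bounds the median of
$U_Q$ by $K$. Also $(\dd_hU_Q)^2\leq U_Q\cH_Q(h)$, so (\ref{BL}) gives
\[
\Var U_Q^r\leq r^2\bra U_Q^{2r-1}\ket\,.
\]
Mean and median differ by at most one standard deviation. Thus
$\bra U_Q\ket\leq K+\bra U_Q\ket^{1/2}$, which bounds the mean. The moments of
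order $2,4,8,\dots$ follow by induction. $\Box$

{\it Proof of the Theorem.} We proceed in six steps: (a) the thermodynamic
limit, (b) comparison of the invariant fields with the heights, (c) convergence,
(d) the upper bound in (3), (e) the lower bounds, and (f) property (4).

(a) We first record some facts about $\rho_B$. It stochastically dominates the
Gamma law $\rho_0$. Hence $\int\gamma^{-2}d\rho_B\leq K$. By dominated
convergence, $\int\gamma^{-1}d\rho_B\to1/(\alpha-1)$ and
$\int\ln\gamma\,d\rho_B\to\int\ln\gamma\,d\rho_0$ as $B\to0$. An integration by
parts gives $\int\gamma^2d\rho_B=(\alpha+1)\int\gamma\,d\rho_B+B^2/4$, so that
\begin{equation}\label{meanG}
\int\gamma\,d\rho_B\leq\alpha+1+B/2\,.
\end{equation}
Put $\tau(B)=B^2/(2\alpha+2+B)$. Under the conditioning of Proposition 2.1(b),
(\ref{WBG}) and (\ref{meanG}) imply
\begin{equation}\label{WB}
\E[W_x|B]\geq\tau(B_x)\,,\qquad
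\mathbb{P}\big(W_x\geq\tfrac12\tau(B_x)\,\big|\,B\big)\geq\tfrac12\,.
\end{equation}

Now fix $\beta$ and translate $\mu_L$ by a uniformly random even vector. This
does not change the law of $(I_x)$. The height differences are tight as
$L\to\infty$, by Proposition 2.1(c) and the uniform convexity of $H$ at fixed
$\beta$. By (\ref{WB}) the $B_x$ are tight too, so states exist.

Given a state, pass to a subsequence of its defining volumes along which the
joint law of the height differences and the $B_x$ converges and $\xi$ is
constant. This assigns $\xi$ to the state. In the limit the height differences
have the limiting law of $\nu_L$. Proposition 2.1(b) holds there without an
exceptional site, since $\rho_B$ is continuous in $B$. The moment bounds for
$\vp(f)$ and $U_Q$ persist by Fatou's lemma.

(b) We show that for $f\in C_c^\infty$, as $\beta\to0$,
\begin{equation}\label{comp}
\sigma_\beta(f)-\vp(f)\to0\,,\qquad\cV_\beta^\pm(f)-M^\pm(f)\to0
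\end{equation}
in probability, and that all these variables have bounded moments of every
order. Sums and maxima over $x$ are taken over the support of $f(\cdot/\xi)$,
one parity at a time.

By (\ref{Uv}), $\sum_xW_x$ is bounded by a constant times a sum of $K_f$
variables $U_Q$. By (\ref{WB}) and Jensen's inequality, $t=\sum_x\tau(B_x)$ thus
has bounded moments. So does $\sum_xB_x^2\leq Kt(1+t)$, and hence so does
$\cV^\pm_\beta(f)$. The regularity in (\ref{MZ}) gives
$e^{v_p^\pm}\leq\xi^{-3/2}e^{2Z_Q}U_Q$ for $p\in Q$, so
$\E\max_xW_x\leq K_f\xi^{-3/2}$. Applying (\ref{WB}) at the site where $B_x$ is
largest shows that $\max_xB_x\to0$ in probability.

Consider
\[
\frac12\sum_{\eps_x=\pm1}f(x/\xi)W_x
=\frac14\sum_{\eps_x=\pm1}f(x/\xi)\frac{B_x^2}{\Gamma_x}\,.
\]
By (\ref{Uv}) the left side differs from $M^\pm(f)$ by at most $K_f/\xi$ in
mean. Given $B$, the right side has variance at most $K_f\sum_xB_x^4$, which
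tends to zero in probability. Its conditional mean is $\cV_\beta^\pm(f)+o(1)$ in
probability, because $4(\alpha-1)=2(N-3)$. This proves the second half of
(\ref{comp}).

For the first half, (\ref{WBG}) gives the identity
\[
\eps_x\ln(\beta I_x)=\vp_x+\eps_xR_x+\eps_x\ln(2\Gamma_x)\,,
\]
where
\[
R_x=\ln\sum_{y\sim x}e^{u_y}-\tfrac12(u_{x+e_1}+u_{x+e_2})
+\tfrac12(u_{x+e_1+e_2}-u_x)\,.
\]
The $R_x$ are translates of one another and satisfy
$|R_x(u+h)-R_x(u)|\leq2G_x(h)$. They thus have a common mean and bounded
moments. The smeared sum of $\eps_xR_x$ has variance $O(\xi^{-2})$ by
Lemma 3.3(a). Its mean tends to zero, since
$\xi^{-2}\sum_{x\in\Z^2}\eps_xf(x/\xi)\to0$.

By step (a), $\Gamma_x$ and $1/\Gamma_x$ have bounded means, so $\ln\Gamma_x$
has bounded moments. On each sublattice, the smeared sum of $\ln\Gamma_x$
differs from its conditional mean by $O(1/\xi)$ in mean square. The conditional
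means of the $\ln\Gamma_x$ tend in probability to one constant, uniformly in
$x$. The two sublattices therefore cancel in the limit. Finally, all moments of
$\vp(f)$ are bounded, by Lemma 3.3(b) and Borell's lemma. This completes (b).

(c) The bounds in (b) and in Lemma 3.3 are uniform on bounded sets of test
functions and homogeneous in $f$. A diagonal argument thus gives a subsequence
along which the joint laws and all moments converge. In the limit,
\begin{equation}\label{L2}
\E\sigma(f)^2\leq K\|f\|_{L^2}^2\,,\qquad
\E\sigma(\dd_jf)^2\leq K\|f\|_{L^2}^2\,.
\end{equation}
By Minlos' theorem $\sigma$ is a random tempered distribution, and $\sigma(f)$
extends to $f\in L^2$. Writing $f=w-\Delta w$ in (\ref{L2}) gives the upper
bound in (2). Borell's lemma passes to the limit and gives
\begin{equation}\label{Lr}
\big(\E|\sigma(f)|^r\big)^{1/r}\leq Kr\|f\|_{-1}\,.
\end{equation}

The even vectors divided by $\xi$ become dense in $\R^2$, which gives
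translation invariance. A shift by one site gives the symmetry
$(\sigma,\cV^\pm)\mapsto(-\sigma,\cV^\mp)$. The symmetries of the square about a
site preserve $\eps_x$.

For reflection positivity, place $x_0$ on the line $x_1=0$ and condition $\mu_L$
on the spins on the lines $x_1=0$ and $x_1=L/2$. The two halves become
independent, with mirror image laws. The reflection preserves $\eps_x$, and
$I_x$ with $0<x_1<L/2$ depends only on one closed half. The resulting positivity
for bounded continuous functions survives both limits.

Let $F$ be the average of $n$ consecutive integer translates, along an axis, of
a bounded Lipschitz function of $\vp(f_1),\dots,\vp(f_j)$. By (\ref{poin}),
Lemma 3.3(a) applies with $O(n)$ squares and $s_Q=O(1/n)$. So $\Var F=O(1/n)$
uniformly in $\beta$ and $L$, which proves ergodicity.

(d) Fix $f$ and $\theta\geq2$, and let $F=\theta\vp(f)$. Choose $k$ with
$9^{k-1}<\theta\leq9^k$. For small $\beta$, cover the support of $f(\cdot/\xi)$
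by at most $K_f\theta$ disjoint squares $Q$ of side $\ell=3^{-k}\xi$. Put
\[
s_Q=\theta\xi^{-2}\sum_{p\in Q}f(p/\xi)\,,\qquad
a_Q=C\|f\|_\infty e^{2Z_Q}\,.
\]
Note that $|s_Q|\leq\|f\|_\infty$. In each $Q$ let $\pm$ be the sign of $s_Q$,
and let
\[
z_Q=\sum_p\pi_Q^\pm(p)\big[v_p^\pm(u+h)-v_p^\pm(u)\big]\,.
\]
Here $\pi^\pm_Q$, $Z_Q$ and $M^\pm(Q)$ are evaluated at $u$. By (\ref{poin}),
(\ref{reg}) and (\ref{MZ}),
\[
F(u+h)-F(u)\leq\sum_Q\big[|s_Q|z_Q+a_Q\|h\|_Q\big]\,.
\]
By (\ref{Dlow}) and the convexity of $\chi$,
\[
D(h|u)\geq\sum_Q\Big[M^\pm(Q)\chi(z_Q)+\sum_{p\in Q}\om_p\psi(g_p(h))\Big]\,.
\]
Let $\cE$ be the event that $a_Q\leq\ell\om_p$ for all $Q$ and all $p\in Q$.
Markov's inequality with third moments gives
$\nu_L(\cE^c)\leq K_f\theta/\ell$, which tends to zero as $\beta\to0$. For
$s\geq0$ and $M>0$,
\[
\sup_z\,[sz-M\chi(z)]=(s+M)\ln(1+s/M)-s\leq s\ln(1+s/M)\,.
\]
Together with (\ref{young}) this shows that on $\cE$ we have
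$\sup_h[F(u+h)-D(h|u)]\leq F(u)+J$, where
\[
J=\sum_Q\Big[|s_Q|\ln\Big(1+\frac{|s_Q|}{M^\pm(Q)}\Big)
+\frac{a_Q^2}{\ell^2}\sum_{p\in Q}\om_p^{-1}\Big]\geq0\,.
\]
By Lemmas 3.2 and 3.3(a), the logarithm has mean at most
\[
K_f+|b_\ell|+\bra|\vp_Q|\ket+\bra Z_Q\ket\leq K_f+k(\ln9+C\alpha^{-1/2})\,.
\]
Consequently
\[
\bra J\ket\leq(1+C\alpha^{-1/2})\,\theta\ln\theta\;\xi^{-2}\sum_p|f(p/\xi)|
+K_f\theta\,.
\]
Apply (\ref{TF}) to $\min(F,t)$, with $t>0$ fixed. Since $\bra F\ket=0$,
\[
\ln\bra e^{\min(F,t)}\ket\leq\bra J\ket
+\bra F^2\ket^{1/2}\nu_L(\cE^c)^{1/2}+t\,\nu_L(\cE^c)\,.
\]
Let $L\to\infty$, then $\beta\to0$, then $t\to\infty$. The result is
\begin{equation}\label{upper}
\ln\E e^{\theta\sigma(f)}\leq
(1+C/\sqrt N)\,\|f\|_{L^1}\,\theta\ln\theta+K_f\theta\,.
\end{equation}

(e) For $w\in C_c^\infty(\R^2)$ take the staggered shift
$h_x=-\frac12\eps_xw(x/\xi)$, minus its spatial average. The subtracted constant
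is immaterial, as $H$ and $\vp$ depend only on differences. Then
$\vp(f)(h)\to\int fw$ as $\beta\to0$. By (\ref{Dup}) and Lemma 3.3(c),
\[
\limsup_{\beta\to0}\ \limsup_{L\to\infty}\ \bra D(h|u)\ket
\leq K\int\big(|\nabla w|^2+\cosh w-1\big)\,.
\]
Since $\bra\dd_hH\ket=0$, a change of variables and Jensen's inequality give
$\ln\bra e^{O}\ket\geq\bra O(u+h)\ket-\bra D(h|u)\ket$ for bounded $O$. Take for
$O$ a truncation of $\vp(f)$, pass to the limit, and remove the truncation. This
yields
\begin{equation}\label{lower}
\ln\E e^{\sigma(f)}\geq\int fw-K\int\big(|\nabla w|^2+\cosh w-1\big)\,.
\end{equation}
Replace $(f,w)$ by $(tf,tw)$, let $t\to0$ and optimize over $w$. This gives the
lower bound in (2). Next replace $(f,w)$ by $(\theta f,w\ln\theta)$ with
$|w|\leq1$. The right side of (\ref{lower}) is then at least
$\theta\ln\theta\int fw-K_w\theta$. The supremum of $\int fw$ over such $w$ is
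$\|f\|_{L^1}$, which gives the lower bound in (3).

(f) A half-open grid square $q$ of side $3^{-k}$ corresponds to a square $Q$ of
side $3^{-k}\xi$. Put
\[
S_Q=\tfrac12\ln\big(M^+(Q)/M^-(Q)\big)-\vp_Q\,.
\]
Reflection in a center line of $Q$ shows that $\bra S_Q\ket=0$. By (\ref{reg}),
(\ref{MZ}) and (\ref{CS}) we have $(\dd_hS_Q)^2\leq CA_Q\cH_Q(h)$. Hence
(\ref{BL}) bounds the mean square of $\sum_q(\int_qf)S_Q$ by
$K\sum_q(\int_qf)^2\leq K_f9^{-k}$. By Lemma 3.3(b), the same bound holds for
$\vp(f)-\sum_q(\int_qf)\vp_Q$.

The mean of $\cV^\pm$ is a multiple of Lebesgue measure, so $\cV^\pm(\dd q)=0$
almost surely. Thus $M^\pm(Q)$ converges in law to $\cV^\pm(q)$, jointly with
the other fields. The limit is positive almost surely, because
$\bra|\ln M^\pm(Q)|\ket\leq K_k$ by (\ref{MZ}). Fatou's lemma gives (4). $\Box$

The non-Gaussianity is not due to contact terms, nor can it be produced by
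taking Wick polynomials of a free field.

COROLLARY 3.4. {\it For infinitely many even $n$ there are
$f_1,\dots,f_n\in C_c^\infty(\R^2)$ with pairwise disjoint supports such that
the connected correlation function of $\sigma(f_1),\dots,\sigma(f_n)$ is
nonzero.}

{\it Proof.} Fix $f\neq0$. By (3) and symmetry, $\ln\E e^{\theta\sigma(f)}$ is
an even real analytic function on $\R$ that is not a polynomial. So the cumulant
$\kappa_n(f,\dots,f)$ is nonzero for infinitely many even $n$. By (\ref{Lr}),
\[
|\kappa_n(f_1,\dots,f_n)|\leq K_n\prod_i\|f_i\|_{-1}\,.
\]
Decompose $f=\sum_qf1_q$ along a grid of mesh $\delta$. The kernel of
$(1-\Delta)^{-1}$ has a logarithmic singularity, so
$\sum_q\|f1_q\|_{-1}^2=O(\delta^2|\ln\delta|)$.

Expand $\kappa_n(f,\dots,f)$ multilinearly. By inclusion--exclusion, the terms
with a repeated square add up to a finite linear combination of sums indexed by
the partitions of $\{1,\dots,n\}$ that have a block of size at least two. In
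each such sum the squares agree within blocks and are otherwise unrestricted. A
singleton block sums to $f$, and each larger block contributes a factor
$O(\delta^2|\ln\delta|)$. These sums therefore vanish as $\delta\to0$. Hence
some term with $n$ distinct squares is nonzero. Approximate each $f1_q$ in $L^2$
by smooth functions supported in the interior of $q$. $\Box$

COROLLARY 3.5. {\it For $f\neq0$ and large $t$,
$\mathbb{P}(|\sigma(f)|>t)\leq\exp(-e^{t/K_f})$. In particular $\sigma$ is not a
Wick polynomial of any Gaussian field.}

{\it Proof.} Use (\ref{upper}) and Markov's inequality, with $\ln\theta$ a small
multiple of $t$. A nonconstant element of a finite sum of Wiener chaoses has
tails at least $e^{-at^2}$ for some $a>0$ and all large $t$
\cite[Chapter 6]{J}. By (2), $\sigma(f)$ is not constant. $\Box$

\section{Conclusions}

For all large $N$, the triviality question of \cite{NS} has a negative answer in
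two dimensions. The standard lattice model, with no added couplings, has
continuum limits in its invariant sector that are reflection positive and
interacting. They realize a possibility raised in \cite{S}: a quantum field
theory arises for a subset of the fields, on which the noncompact symmetry acts
trivially. The mechanism uses the bipartite structure of the square lattice and
the limit $\beta\to0$. It does not conflict with infrared freedom of the
Goldstone modes at fixed $\beta$.

We expect $\sigma$ to be the sinh-Gordon field with squared coupling of order
$1/N$, and $\cV^\pm$ to be its vertex operators. We have not proved this
identification. Nor have we proved uniqueness of the limit, invariance under all
rotations, or a mass gap. A natural route would be a central limit theorem for
the staggered mode in the presence of the marginal Goldstone modes. The behavior
at small $N$, where our multiscale bound does not apply, also remains open.

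\begin{thebibliography}{99}

\bibitem{ABBD} O.~Abdelghani, R.~Bauerschmidt, T.~Bodineau and B.~Dagallier,
Log-Sobolev inequality for the sinh-Gordon model, arXiv:2609.28091.

\bibitem{BOW} N.~Barashkov, J.~Oikarinen and M.~D.~Wong, Small deviations of
Gaussian multiplicative chaos and the free energy of the two-dimensional
massless Sinh--Gordon model, arXiv:2408.16574.

\bibitem{BoL} S.~Bobkov and M.~Ledoux, From Brunn--Minkowski to Brascamp--Lieb
and to logarithmic Sobolev inequalities, Geom. Funct. Anal. {\bf 10} (2000) 1028.

\bibitem{Bo} C.~Borell, Convex measures on locally convex spaces,
Ark. Mat. {\bf 12} (1974) 239.

\bibitem{BL} H.~J.~Brascamp and E.~H.~Lieb, On extensions of the
Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for
log concave functions, and with an application to the diffusion equation,
J. Funct. Anal. {\bf 22} (1976) 366.

\bibitem{CE} D.~Cordero-Erausquin, Transport inequalities for log-concave
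measures, quantitative forms and applications, arXiv:1504.06147.

\bibitem{DNW} A.~Duncan, M.~Niedermaier and P.~Weisz, Noncompact sigma-models:
Large $N$ expansion and thermodynamic limit, Nucl. Phys. {\bf B791} (2008) 193
[arXiv:0706.2929].

\bibitem{FG} J.~J.~Friess and S.~S.~Gubser, Non-linear sigma models with
anti-de Sitter target spaces, Nucl. Phys. {\bf B750} (2006) 111.

\bibitem{HS} M.~Hairer and R.~Steele, The $\Phi^4_3$ measure has sub-Gaussian
tails, J. Stat. Phys. {\bf 186} (2022) 38.

\bibitem{J} S.~Janson, {\it Gaussian Hilbert Spaces}, Cambridge University
Press, 1997.

\bibitem{K} J.-P.~Kahane, Sur le chaos multiplicatif,
Ann. Sci. Math. Qu\'ebec {\bf 9} (1985) 105.

\bibitem{NS} M.~Niedermaier and E.~Seiler, The large $N$ expansion in
hyperbolic sigma-models, arXiv:0711.3756.

\bibitem{OAI} OpenAI, The canonical massive continuum limit of the
two-dimensional O(3) model, preprint (2026), github.com/openai/math.

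\bibitem{S} E.~Seiler, The strange world of non-amenable symmetries,
arXiv:1011.2960.

\bibitem{SZ} T.~Spencer and M.~R.~Zirnbauer, Spontaneous symmetry breaking of a
hyperbolic sigma model in three dimensions,
Commun. Math. Phys. {\bf 252} (2004) 167.

\bibitem{W} D.~B.~Wilson, Generating random spanning trees more quickly than
the cover time, Proc. 28th ACM Symposium on Theory of Computing (1996) 296.

\end{thebibliography}
\end{document}
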